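# Yangians of quivers, Steinberg algebras, and irreducible characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the Maulik–Okounkov Yangian $\mathsf Y_Q$ of an arbitrary quiver by a support condition. An operator on the equivariant cohomology of Nakajima varieties comes from $\mathsf Y_Q$ if and only if it is given by a class on a certain one-sided Steinberg variety. No equivariant parameter is inverted.

We then classify the simple modules in category $\mathcal O$ for every value of the parameters with $\hbar\neq0$, and show that each weight multiplicity is the rank of a push-forward map on a graded quiver variety. At non-resonant parameters, all these ranks are computed by a Kazhdan–Lusztig algorithm. We show by example that the algorithm can fail at a resonance.

## 1. Introduction

### 1.1 The Yangian of a quiver

**1.1.1.** Let $Q$ be a finite quiver with vertex set $I$, possibly with loops and multiple edges. Maulik and Okounkov [MO] attach to it an algebra $\mathsf Y=\mathsf Y_Q$, generated by the matrix coefficients of geometric $R$-matrices. It acts on
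$$H(\mathsf w)=\bigoplus_{\mathsf v}H_{\mathsf T}^\bullet(\mathcal M(\mathsf v,\mathsf w)),$$
where $\mathcal M(\mathsf v,\mathsf w)$ is the Nakajima variety with $\theta>0$ and $\mathsf T=\mathsf T_{\rm edge}\times\mathsf T_{\mathsf w}$ is the product of the edge and framing tori. The algebra $\mathsf Y$ governs the quantum cohomology of these varieties.

We consider two basic questions about it. Which operators on $H(\mathsf w)$ belong to $\mathsf Y$? What are its irreducible representations and their characters? For affine Hecke algebras, both questions are answered by the Steinberg variety [KL, CG].

**1.1.2.** Let $\pi:\mathcal M(\mathsf v,\mathsf w)\to\mathcal M_0(\mathsf w)=\bigcup_{\mathsf v}\mathcal M_0(\mathsf v,\mathsf w)$ be the semisimplification map. The union is formed by adding zero representations. The space $\mathcal M_0(0)$ of unframed representations acts on $\mathcal M_0(\mathsf w)$ by direct sum, and we set
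$$\mathsf Z=\{(x,y)\ :\ \pi(x)\in\pi(y)\oplus\mathcal M_0(0)\}\subset\mathcal M(\mathsf v,\mathsf w)\times\mathcal M(\mathsf v',\mathsf w).$$
This is a closed subvariety, proper over the first factor.

**Theorem 1.** *For all $Q,\mathsf v,\mathsf v',\mathsf w$, a map*
$$H^\bullet_{\mathsf T}(\mathcal M(\mathsf v',\mathsf w))\to H^\bullet_{\mathsf T}(\mathcal M(\mathsf v,\mathsf w))$$
*is induced by an $H^\bullet_{\mathsf T}(\mathrm{pt})$-linear combination of elements of $\mathsf Y$ if and only if it is the convolution with a class in $H_\bullet^{\mathsf T}(\mathsf Z)$.*

Here $H_\bullet$ is Borel–Moore homology, and all coefficients are complex. For a Dynkin quiver, $\mathcal M_0(0)$ is a point and $\mathsf Z$ is the usual Steinberg variety. In general $\mathsf Z$ is not symmetric: the Yangian may add any unframed module, but it removes only nilpotent ones.

### 1.2 Irreducible representations

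**1.2.1.** A point of $\operatorname{Lie}\mathsf T_{\rm edge}$ is a number $\hbar$ together with numbers $t_h$, one for each arrow $h$ of the doubled quiver, such that $t_h+t_{\bar h}=\hbar$. Whenever we discuss modules, we specialize $\mathsf Y$ at such a point, subject only to $\hbar\ne0$.

A *weight* is a character of the commutative subalgebra $\mathsf Y^0$ generated by the tautological classes $\operatorname{ch}_k\mathcal V_i$ and $\operatorname{ch}_k\mathcal W_i$. We record it by the pair of generating series
$$V=\Big(\sum_k\operatorname{ch}_k\mathcal V_i\,z^k\Big)_{i\in I},\qquad W=\Big(\sum_k\operatorname{ch}_k\mathcal W_i\,z^k\Big)_{i\in I}$$
in $\Lambda=\mathbb C[[z]]^I$. The classes $\operatorname{ch}_k\mathcal W_i$ are central, so $W$ is constant on a simple module $L$. We write $L_V$ for its generalized weight spaces.

Put $\delta_{i,s}=e^{sz}\delta_i$. A finite sum $V=\sum V_{i,s}\delta_{i,s}$ with $V_{i,s}\in\mathbb N$ is called *effective*. We identify it with an $(I\times\mathbb C)$-graded vector space of that dimension. We call $W\in\Lambda$ *rational* if
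$$D=(1-e^{-\hbar z})\,W$$
is a finite integer combination $\sum D_{i,s}\delta_{i,s}$. Equivalently, the series $\psi_i(u)$, defined for effective $W$ by
$$\psi_i(u)=\prod_a\Big(\frac{u-a+\hbar}{u-a}\Big)^{W_{i,a}}=\prod_s(u-s)^{-D_{i,s}}$$
and extended polynomially to all $W$, are rational functions.

**1.2.2.** Category $\mathcal O$ consists of the modules on which $\mathsf v=\operatorname{ch}_0\mathcal V$ acts semisimply, with finite-dimensional eigenspaces and with eigenvalues in finitely many translates of $\mathbb N^I$. For every $W\in\Lambda$ there is a simple module $L(W)$ of lowest weight $(0,W)$; see Section 4.1.

An effective $W$ determines $\mathsf w$ and, together with the $t_h$, a point of $\operatorname{Lie}\mathsf T$. Its fixed locus is a disjoint union of graded quiver varieties $\mathcal M(V,W)$. The specialization of $H(\mathsf w)$ at this point is
$$H(W)=\bigoplus_VH^\bullet(\mathcal M(V,W)).$$
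Let $\mathcal N(V,W)\subset\mathcal M(V,W)$ be the locus where the outgoing framing map $B$ vanishes.

**Theorem 2.** *Let $Q$ and the parameters be arbitrary, with $\hbar\ne0$.*

1. *The simple objects of $\mathcal O$ are exactly the modules $L(W)$ with $W$ rational, tensored by one-dimensional modules.*
2. *If $W$ is effective, then $L(W)$ is the socle of $H(W)$, and*
$$L(W)_V=\operatorname{Im}\big(H_\bullet(\mathcal N(V,W))\to H^\bullet(\mathcal M(V,W))\big).$$
3. *If $W$ is rational, then every weight $V$ of $L(W)$ is effective, and $\dim L(W)_V$ depends on $W$ only through the numbers $D_{i,s}$ with $V_{i,s}\ne0$.*

Any finitely many numbers $D_{i,s}$ are realized by an effective $W$. Hence parts 2 and 3 together give every weight multiplicity of every simple module in $\mathcal O$.

**1.2.3.** We call the parameters *non-resonant* if the origin is their only fixed point in $\mathcal M_0(0)$. This holds if no oriented cycle of the doubled quiver has $\sum t_h=0$. In particular, it holds for every quiver when $t_h=\hbar/2$, and always when $Q$ is a tree. For the Jordan quiver the condition is $t_1t_2\neq0$, so every nonzero rational value of $t_1/t_2$ is allowed.

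Define the Cartan operator on $\Lambda$ by $\mathbb C[[z]]$-linearity and
$$\mathsf C\,\delta_{i,s}=\delta_{i,s}+\delta_{i,s+\hbar}-\sum_{h:i\to j}\delta_{j,s+t_h},$$
and set
$$P_V^W(t)=\sum_k\dim H^k(\mathcal M(V,W))\,t^{\,k-\dim\mathcal M(V,W)}.$$
These polynomials are computed combinatorially in Section 6.3.

**Theorem 3.** *Suppose the parameters are non-resonant and $W$ is effective. Put $\ell_0^W=m_0^W=1$. For $V\ne0$, the conditions*
$$\ell_V^W+m_V^W=P_V^W-\sum_{0<U<V}m_U^W\,\ell_{V-U}^{\,W-\mathsf CU},\qquad\ell^W_V(t)=\ell^W_V(t^{-1}),\qquad m_V^W\in t^{-1}\mathbb Z[t^{-1}]\tag{1}$$
*determine $\ell^W_V$ and $m^W_V$ recursively, and $W-\mathsf CU$ is effective whenever $m_U^W\neq0$. We have*
$$\dim L(W)_V=\ell^W_V(1).$$
*The composition factors of $H(W)$ are the simple modules of lowest weight $(U,W)$, with multiplicities $m^W_U(1)$. The polynomial $m_U^W$ is the Poincaré polynomial of an intersection cohomology stalk.*

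### 1.3 Earlier work

**1.3.1.** Convolution actions of quantum loop algebras and of Yangians of Kac–Moody type were constructed by Nakajima [N1] and Varagnolo [V]. Surjectivity onto the convolution algebra is due to Ginzburg and Vasserot [GV] in type $A$. Fujita [F] compared the two algebras after certain completions in Dynkin type.

Our proof of Theorem 1 rests on three substantial results. These are the comparisons of the Yangian with cohomological Hall algebras by Botta and Davison [BD] and by Schiffmann and Vasserot [SV], and the Kirwan surjectivity theorem of McGerty and Nevins [MN]. We add to them the variety $\mathsf Z$ and an analysis of its stratification.

**1.3.2.** For Dynkin quivers, Theorem 3 is the Yangian form of Nakajima's theorem [N1, N2], and its proof follows his strategy and that of [CG]. Related geometry for acyclic quivers appears in [KQ]. The difficulty in general is that $\mathsf Y$ need not be generated by simple root vectors once the parameters are specialized.

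Rational weights, and their interpolation from Kirillov–Reshetikhin modules, come from [HJ, MY]. The function $f$ of Section 5.1 is the potential used by Varagnolo and Vasserot [VV]. For quantum loop algebras of Kac–Moody type, Neguț [Ne] describes weight multiplicities by residues in a shuffle algebra. His description is the closest algebraic counterpart of Theorem 2.

**1.3.3.** At resonant parameters our answer is less explicit. Theorem 2 gives each multiplicity as a rank, but we do not have a combinatorial algorithm for it. Section 6.4 shows that (1) is not one. The conjectures of [MO] on the quantum product and its monodromy are not addressed here.

## 2. Preliminaries

### 2.1 Nakajima varieties

**2.1.1.** A point of $\mathcal M(\mathsf v,\mathsf w)$ is an isomorphism class of data $x=(X_h,A,B)$. Here $X_h$ are the arrows of the double, $A:\mathbb C^{\mathsf w}\to\mathbb C^{\mathsf v}$, and $B:\mathbb C^{\mathsf v}\to\mathbb C^{\mathsf w}$. They satisfy
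$$\sum_{h\in Q}[X_h,X_{\bar h}]+AB=0,$$
and the image of $A$ generates $\mathbb C^{\mathsf v}$ under the $X_h$.

Scaling all maps contracts $\mathcal M_0$ to the origin, so the smooth variety $\mathcal M$ is homotopy equivalent to the projective variety $\mathcal L=\pi^{-1}(0)$. We use the following standard facts [N1, SV]. The cohomology of $\mathcal M$ is pure. The module $H^\bullet_{\mathsf T}(\mathcal M)$ is free, with dual $H_\bullet^{\mathsf T}(\mathcal L)$. The fixed locus $\mathcal M^{\mathsf T}$ is compact.

By localization, the operator defined by a correspondence depends only on its class in $H^\bullet_{\mathsf T}(\mathcal M\times\mathcal M')$.

The variety $\mathcal M(V,W)$ parameterizes graded data in which $X_h,A,B$ have degrees $t_h,0,\hbar$. It is again smooth, with pure cohomology.

**2.1.2.** Let $K_x$ be the largest subspace of $\ker B$ preserved by all $X_h$. It is a module over the preprojective algebra $\Pi$. We call $x$ *regular* if $K_x=0$. The quotient $x^{\rm reg}=x/K_x$ is regular, and
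$$\pi(x)=x^{\rm reg}\oplus K_x^{\rm ss}.\tag{2}$$
Both summands are determined by $\pi(x)$, the second up to zero representations. The condition $\dim x^{\rm reg}\le\mathsf u$ is closed.

The direct sum map
$$\mathcal M_0(\mathsf v',\mathsf w)\times\mathcal M_0(\mathsf v,0)\to\mathcal M_0(\mathsf v+\mathsf v',\mathsf w)$$
commutes with scaling, and the preimage of the origin is the origin. It is therefore finite. This shows that $\mathsf Z$ is closed and proper over its first factor. Clearly $\mathsf Z\circ\mathsf Z\subset\mathsf Z$.

### 2.2 Classes of lowest weight

**2.2.1.** For a variety or a quotient stack $X$, the mixed Hodge structure on $H_k(X)$ has weights $\ge-k$. Equivariant groups are defined by finite-dimensional approximation. We write $H^{\rm low}_k(X)$ for the part of weight $-k$.

**Lemma 2.1.**

1. *Restriction to an open subset and pull-back to a vector bundle are surjective on $H^{\rm low}$. So is forgetting a torus action.*
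2. *If $X\subset M$ is closed and $M$ is smooth with pure cohomology, then $H_\bullet(X)$ and $H^{\rm low}_\bullet(X)$ have the same image in $H^\bullet(M)$.*

*Proof.* If $X^\circ\subset X$ is open, the boundary map $H_k(X^\circ)\to H_{k-1}(X\setminus X^\circ)$ kills weight $-k$. Morphisms of mixed Hodge structures are strict, so restriction is surjective on $H^{\rm low}$. Pull-back to a vector bundle is an isomorphism. Forgetting a torus action is pull-back to a torus bundle, which is open in a vector bundle. Part 2 follows from strictness. ∎

### 2.3 Hecke correspondences

**2.3.1.** Let $\mathfrak X(\alpha)$ be the stack of $\Pi$-modules of dimension $\alpha$, and let $\mathfrak X^{\rm nil}(\alpha)$ be its nilpotent locus. Their equivariant homology groups are free over $H^\bullet_{\mathsf T}(\mathrm{pt})$; see [SV].

Let $\mathcal H(\mathsf u,\mathsf v)$ parameterize surjections $x\to z$ of stable framed representations, of dimensions $\mathsf v$ and $\mathsf u$, which are the identity on the framing. The kernel $K$ is a $\Pi$-module, so we have maps
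$$\mathcal M(\mathsf u,\mathsf w)\times\mathfrak X(\mathsf v-\mathsf u)\xleftarrow{\ q\ }\mathcal H(\mathsf u,\mathsf v)\xrightarrow{\ p\ }\mathcal M(\mathsf v,\mathsf w).$$
The map $p$ is proper, and $q$ is quasi-smooth for the natural derived structures. A class $\xi\in H^{\mathsf T}_\bullet(\mathfrak X)$ acts on $H(\mathsf w)$ by
$$\rho(\xi)=p_*q^!(\,\cdot\boxtimes\xi);$$
see [SV, §2.2]. For $\eta\in H_\bullet^{\mathsf T}(\mathfrak X^{\rm nil})$, the operator $\rho(\eta)$ preserves $\bigoplus H_\bullet^{\mathsf T}(\mathcal L)$. It therefore has a transpose $\rho(\eta)^{\sf t}$ acting on $H(\mathsf w)$.

**2.3.2. Lemma 2.2.** *Over the locus where $z$ is regular, $q$ is smooth and identifies $\mathcal H$ with an open substack of a vector bundle.*

*Proof.* An extension of $z$ by $K$ is given by off-diagonal blocks of $X_h$ and $A$. The moment map equation is linear in these blocks. The cokernel of this linear map is dual to the space of maps $K\to z$ that commute with all $X_h$ and are killed by $B$. That space is zero when $z$ is regular.

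Changes of splitting act freely, because $z$ is generated by the framing. Thus extensions form a vector bundle, in which stability is an open condition. ∎

### 2.4 Facts about the Yangian

**2.4.1.** The algebra $\mathsf Y=\bigoplus_{\alpha\in\mathbb Z^I}\mathsf Y_\alpha$ is graded by the change in $\mathsf v$. We write $\alpha>0$ for $\alpha\in\mathbb N^I\setminus0$. We use the following results.

**(Y1)** [MO, Proposition 4.8.2, §§5.3, 5.5]. The algebra $\mathsf Y$ is generated by $\mathsf Y^0$ and the Lie algebra $\mathfrak g_Q$. The latter is spanned by the matrix coefficients of the classical $R$-matrices $\mathbf r$ in the auxiliary spaces $H(\delta_i)$. On $H(\delta_i)\otimes H(\mathsf w)$, the operator $\mathbf r$ is given by a cycle supported on the fiber product over $\mathcal M_0(\delta_i+\mathsf w)$.

Moreover, $\operatorname{gr}\mathsf Y=\mathcal U(\mathfrak g_Q[u])$, every root is positive or negative, and the tautological classes lift the Cartan currents. Hence $\mathsf Y$ is spanned by products $y_+y_0y_-$, where $y_0\in\mathsf Y^0$ and each $y_\pm$ is either $1$ or homogeneous of degree $\pm\alpha$ for some $\alpha>0$.

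**(Y2)** [MO, Theorem 4.7.1, §§5.2, 5.5]. Multiplying $R$-matrices defines a coproduct, for which the $\operatorname{ch}_k\mathcal W_i$ are primitive. The vacuum matrix element of the $R$-matrix with auxiliary space $H(\delta_i)$ is
$$\mathsf t_i(u)=\prod_x\frac{u-x}{u-x-\hbar},$$
where $x$ runs over the Chern roots of $\mathcal V_i$.

**(Y3)** [BD]. The preprojective cohomological Hall algebra is isomorphic to a half of $\mathsf Y$, without localization and compatibly with the actions. Thus each $\xi\in H_\bullet^{\mathsf T_{\rm edge}}(\mathfrak X)$ gives an element of $\mathsf Y$ acting by $\rho(\xi)$ on every $H(\mathsf w)$.

**(Y4)** [SV, Theorem 1.1 and the duality preceding it]. The nilpotent Hall algebra is isomorphic to a half of the transposed Yangian. Thus each $\eta\in H_\bullet^{\mathsf T_{\rm edge}}(\mathfrak X^{\rm nil})$ gives an element of $\mathsf Y$ acting by $\rho(\eta)^{\sf t}$ on every $H(\mathsf w)$.

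**(Y5)** [MN]. Tautological classes generate $H^\bullet_{\mathsf T}(\mathcal M(\mathsf v,\mathsf w))$ over $H_{\mathsf T}^\bullet(\mathrm{pt})$.

We need (Y3) and (Y4) only up to signs depending on the dimension vectors, so the choice of polarization plays no role.

## 3. The Yangian as a Steinberg algebra

### 3.1 Supports

**3.1.1.** We first show that $\mathsf Y$ acts by classes on $\mathsf Z$. Since $\mathsf Z\circ\mathsf Z\subset\mathsf Z$, it is enough to treat the generators in (Y1). The tautological classes are supported on the diagonal.

A matrix coefficient of $\mathbf r$ is obtained by inserting a cohomology class of $\mathcal M(\alpha,\delta_i)$ in the source and a homology class of $\mathcal L(\alpha',\delta_i)$ in the target. It is the push-forward of a class supported on quadruples $(z',x,z,y)$ with
$$\pi(z')=0,\qquad\pi(z'\oplus x)=\pi(z\oplus y).$$
This locus is proper over $x$.

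The invariants given by paths that begin and end at the auxiliary framing vanish on $z'$, and hence on $z$. Since $z$ is stable, its map $B$ is zero. Thus $\pi(z)\in\mathcal M_0(0)$ and $(x,y)\in\mathsf Z$.

### 3.2 Unframed correspondences

**3.2.1.** Let $\mathfrak D\subset\mathfrak X(\alpha)\times\mathfrak X(\beta)$ be the closed substack of pairs $(K,K')$ with
$$K^{\rm ss}\in K'^{\,\rm ss}\oplus\mathcal M_0(0).$$
It is the preimage of a subvariety $\mathfrak D_0\subset\mathcal M_0(\alpha,0)\times\mathcal M_0(\beta,0)$ which is finite over the first factor.

**Lemma 3.1.** *The image of $H_\bullet^{\mathsf T}(\mathfrak D)$ in $H_\bullet^{\mathsf T}(\mathfrak X(\alpha)\times\mathfrak X(\beta))$ is contained in the image of*
$$H_\bullet^{\mathsf T}(\mathfrak X(\alpha))\otimes H_\bullet^{\mathsf T}(\mathfrak X^{\rm nil}(\beta)).$$

*Proof.* Let $\mathcal F$ be the direct image on $\mathcal M_0(\alpha,0)\times\mathcal M_0(\beta,0)$ of the dualizing complex of $\mathfrak X(\alpha)\times\mathfrak X(\beta)$. The cohomology of $\mathcal F$ with supports in a closed subset is the Borel–Moore homology of the preimage of that subset.

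Let $\mathrm{pr}$ be the first projection and $\iota$ its zero section. Since $\mathfrak D_0$ is proper over the first factor, the map
$$\mathrm{pr}_*R\Gamma_{\mathfrak D_0}\mathcal F=\mathrm{pr}_!R\Gamma_{\mathfrak D_0}\mathcal F\to\mathrm{pr}_*\mathcal F$$
factors through $\mathrm{pr}_!\mathcal F$.

The complex $\mathcal F$ is equivariant for the scaling of the second factor, which contracts that factor to the origin. By the contraction lemma (see [Br]), $\iota^!\mathcal F\to\mathrm{pr}_!\mathcal F$ is an isomorphism. The cohomology of $\iota^!\mathcal F$ is $H^{\mathsf T}_\bullet(\mathfrak X(\alpha)\times\mathfrak X^{\rm nil}(\beta))$, and the Künneth formula concludes the proof. ∎

**3.2.2.** Fix $\mathsf u$, and put $\alpha=\mathsf v-\mathsf u$ and $\beta=\mathsf v'-\mathsf u$. The fiber product of two Hecke correspondences parameterizes diagrams $x\to z\leftarrow y$. It has maps
$$\mathcal M(\mathsf u,\mathsf w)\times\mathfrak X(\alpha)\times\mathfrak X(\beta)\xleftarrow{\ \mathbf q\ }\mathcal H(\mathsf u,\mathsf v)\times_{\mathcal M(\mathsf u,\mathsf w)}\mathcal H(\mathsf u,\mathsf v')\xrightarrow{\ \mathbf p\ }\mathcal M(\mathsf v,\mathsf w)\times\mathcal M(\mathsf v',\mathsf w),$$
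with $\mathbf q$ quasi-smooth and $\mathbf p$ proper.

On $\mathsf Z$ we have $x^{\rm reg}=y^{\rm reg}$. Let $\mathsf Z_{\mathsf u}$ be the stratum where this representation has dimension $\mathsf u$, and define $\mathsf Z_{\le\mathsf u}$ accordingly. If the two kernels of a diagram $x\to z\leftarrow y$ form a point of $\mathfrak D$, then $(x,y)\in\mathsf Z_{\le\mathsf u}$. We obtain a map
$$\Theta_{\mathsf u}=\mathbf p_*\mathbf q^!:\ H_\bullet^{\mathsf T}(\mathcal M(\mathsf u,\mathsf w)\times\mathfrak D)\to H_\bullet^{\mathsf T}(\mathsf Z_{\le\mathsf u}).$$

**Proposition 3.2.**

1. *Every class in the image of $\Theta_{\mathsf u}$ acts by an element of $H^\bullet_{\mathsf T}(\mathrm{pt})\cdot\mathsf Y$.*
2. *Every lowest weight class in $H^{\mathsf T}_\bullet(\mathsf Z_{\mathsf u})$ is the restriction of a class in the image of $\Theta_{\mathsf u}$.*

*Proof.* By the Künneth formula, the source of $\Theta_{\mathsf u}$ is spanned by classes $\tau\boxtimes\gamma$. The operator $\Theta_{\mathsf u}(\tau\boxtimes\gamma)$ depends only on its class in the ambient product. Virtual pull-back commutes with proper push-forward, so this class depends only on the image of $\gamma$ in the homology of $\mathfrak X(\alpha)\times\mathfrak X(\beta)$.

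By Lemma 3.1, that image equals $\sum\xi_k\boxtimes\eta_k$ with each $\eta_k$ nilpotent. By functoriality of virtual pull-backs, the operator is
$$\sum_k\rho(\xi_k)\circ(\tau\cup\cdot)\circ\rho(\eta_k)^{\sf t}.$$
Part 1 now follows from (Y3), (Y5) and (Y4).

A diagram over $\mathfrak D$ maps to $\mathsf Z_{\mathsf u}$ exactly when $z$ is regular. In that case its kernels are $K_x$ and $K_y$. Conversely, by (2), every point of $\mathsf Z_{\mathsf u}$ gives such a diagram. Thus $\mathbf p$ restricts to a proper bijection over $\mathsf Z_{\mathsf u}$, and so to an isomorphism on homology.

By Lemma 2.2, the space of these diagrams is open in a vector bundle over an open substack of $\mathcal M(\mathsf u,\mathsf w)\times\mathfrak D$. On it, $\mathbf q^!$ is the ordinary smooth pull-back. Part 2 follows from Lemma 2.1. ∎

### 3.3 Proof of Theorem 1

**3.3.1.** One implication was proved in Section 3.1. For the other, let $\mathsf Z'$ be the union of the strata $\mathsf Z_{\mathsf u}$ over a downward closed set of dimension vectors. We show, by induction on the size of this set, that every $\gamma\in H^{\mathsf T}_\bullet(\mathsf Z')$ acts by an element of $H^\bullet_{\mathsf T}(\mathrm{pt})\cdot\mathsf Y$.

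By Lemma 2.1(2), we may assume that $\gamma$ has lowest weight without changing its operator. Let $\mathsf u$ be maximal in the set, so that $\mathsf Z_{\mathsf u}$ is open in $\mathsf Z'$. Proposition 3.2 gives a class on $\mathsf Z_{\le\mathsf u}\subset\mathsf Z'$ that acts through the Yangian and agrees with $\gamma$ on $\mathsf Z_{\mathsf u}$. The difference comes from $\mathsf Z'\setminus\mathsf Z_{\mathsf u}$, and the induction hypothesis applies. ∎

## 4. Lowest weight modules

### 4.1 Construction

**4.1.1.** From now on the parameters are specialized and $\hbar\neq0$. Effective elements are Zariski dense in $\Lambda$: a polynomial in finitely many Taylor coefficients that vanishes on all of them is zero. We refer to this as *density*.

A simple module in $\mathcal O$ contains a $\mathsf Y^0$-eigenvector killed by every $\mathsf Y_{-\alpha}$ with $\alpha>0$. By (Y1), the diagonal matrix coefficient at this vector is determined by its weight. Hence the module is determined by that weight.

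For effective $W$, let $\phi_W(y)$ be the vacuum matrix element of $y\in\mathsf Y$ in $H(W)$. By (Y1) it is a polynomial in $W$, so it extends uniquely to all $W\in\Lambda$. We put
$$L(W)=\mathsf Y/\{y:\phi_W(\mathsf Yy)=0\}.$$
By density, the image of $1$ is a lowest weight vector of weight $(0,W)$. Every nonzero submodule contains this vector, so $L(W)$ is simple. Moreover,
$$\dim L(W)_{\mathsf v}=\text{the rank of the form }\phi_W(yy')\text{ on }\mathsf Y_{-\mathsf v}\times\mathsf Y_{\mathsf v}.\tag{3}$$

**4.1.2.** Since $\hbar\ne0$, the coefficients of the $\mathsf t_i(u)$ generate the same algebra as the $\operatorname{ch}_k\mathcal V_i$. By (Y2), the coproduct of $\mathsf t_i$ is $\mathsf t_i\otimes\mathsf t_i$ plus terms that are strictly triangular for the grading of the first factor. Therefore weights add in tensor products. In particular,
$$L(W+W')\ \text{ is a subquotient of }\ L(W)\otimes L(W').\tag{4}$$

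### 4.2 Proof of Theorem 2(2)

**4.2.1.** For $\mathsf v=0$, the variety $\mathsf Z$ is $\mathcal L(\mathsf v',\mathsf w)$. By Theorem 1, every linear functional on $H_{\mathsf T}^\bullet(\mathcal M(\mathsf v',\mathsf w))$, viewed as a map to the vacuum line, comes from the Yangian. This persists after specialization. Hence every nonzero submodule of $H(W)$ contains the vacuum vector, and the socle is
$$\mathsf Y\cdot\mathsf{vac}=L(W).$$

**4.2.2.** For $\mathsf v'=0$, the variety $\mathsf Z$ is $\mathcal N=\{B=0\}$. By Theorem 1, $\mathsf Y\cdot\mathsf{vac}$ is the image of $H^{\mathsf T}_\bullet(\mathcal N)$ in $H(W)$.

By the localization theorem, this is the image of $\bigoplus_VH^{\mathsf T}_\bullet(\mathcal N(V,W))$ multiplied by the Euler class of the normal bundle to the fixed locus. By Lemma 2.1, the image is unchanged if we use non-equivariant homology. It is an ideal, and the specialized Euler class is invertible, so the Euler class may be dropped. ∎

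### 4.3 One-dimensional modules

**4.3.1. Proposition 4.1.** *For every $U\in\Lambda$ there is a one-dimensional $\mathsf Y$-module $\chi_U$ of weight $(U,\mathsf CU)$.*

*Proof.* Let $\widetilde{\mathsf Y}$ be the free algebra on the $R$-matrix coefficients that generate $\mathsf Y$. Define a character $\chi_U$ of $\widetilde{\mathsf Y}$ by letting the $R$-matrix with auxiliary space $H(\delta_i)$ act by the scalar $\mathsf t_i(u)|_{\mathcal V=U}$. It depends polynomially on $U$, and $\chi_U\otimes\chi_{U'}=\chi_{U+U'}$. By density, it suffices to prove the claim for $U=\delta_{j,s}$.

Take $W=\delta_{j,s}+\delta_{j,s+\hbar}$. Consider the point of $\mathcal M(U,W)$ with $A,B\ne0$ and all $X_h=0$. It corresponds to a path of length zero in the setting of [MO, §6.2]. By [MO, Proposition 6.2.1], restriction to the slice at this point is a map
$$H(W)\to H(W-\mathsf CU)$$
which intertwines the $R$-matrices up to a scalar. The bundle $\mathcal V$ restricts to $\mathcal V'+U$, so by (Y2) the scalar is the one defining $\chi_U$.

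The map sends $1\in H^\bullet(\mathcal M(U,W))$ to the vacuum vector. Its image therefore contains $\chi_U\otimes L(W-\mathsf CU)$. This is consequently a $\mathsf Y$-module, of lowest weight $(U,W)$.

Now tensor it with $L(\mathsf CU-W)$. By (4), the product has $\chi_U\otimes L(0)=\chi_U$ as a subquotient, with weight $(U,\mathsf CU)$. ∎

It follows that the simple module of lowest weight $(U,W)$ is
$$\chi_U\otimes L(W-\mathsf CU).\tag{5}$$

## 5. Strings and locality

### 5.1 A vanishing theorem

**5.1.1.** Fix $i\in I$ and $a\in\mathbb C$, and consider the string
$$S_k=\delta_{i,a}+\delta_{i,a-\hbar}+\dots+\delta_{i,a-(k-1)\hbar}.$$

**Proposition 5.1.** *If $V\ne0$ and $V_{i,a}=0$, then $L(S_k)_V=0$.*

*Proof.* Let $N$ be a regular nilpotent endomorphism of $W=S_k$ of degree $-\hbar$. Then $W$ is generated under $N$ by $W_{i,a}$. Up to sign, the function
$$f=\operatorname{tr}(NBA)$$
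is the Hamiltonian of the action of $N$ on $\mathcal M(\mathsf v,\mathsf w)$.

We claim that $f$ has no critical points on $\mathcal M(V,W)$. It has degree zero for the grading, so its differential vanishes on the normal directions to the fixed locus. A critical point on $\mathcal M(V,W)$ is therefore a zero of the vector field of $N$.

At such a zero there is $\varphi\in\operatorname{End}V$ with $AN=\varphi A$. Since $V_{i,a}=0$, the map $A$ kills $W_{i,a}$. It then kills every $N^jW_{i,a}$, so $A=0$. This contradicts stability and proves the claim.

The function $f$ is pulled back along the proper map $\pi$ from a homogeneous function $g$ on a cone. Vanishing cycles commute with proper push-forward, so the vanishing cycles of $g$ with coefficients in $\pi_*\mathbb C$ are zero. Taking the stalk at the origin and using homogeneity, we see that
$$H^\bullet(\mathcal M(V,W))\to H^\bullet(f^{-1}(1))$$
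is an isomorphism.

Since $\mathcal N(V,W)\subset f^{-1}(0)$, every class pushed forward from $\mathcal N(V,W)$ vanishes. Now apply Theorem 2(2). ∎

### 5.2 Interpolation

**5.2.1.** For $b\in\mathbb C$, put
$$W_{a,b}=\frac{e^{az}-e^{bz}}{1-e^{-\hbar z}}\,\delta_i .$$
Its Taylor coefficients are polynomials in $b$, and $W_{a,a-k\hbar}=S_k$.

**Proposition 5.2.** *The module $L(W_{a,b})$ lies in $\mathcal O$. Each of its weights $V\ne0$ is effective and has $V_{i,a}>0$.*

*Proof.* Fix $\mathsf v\neq0$, and let $n=\sum_j\mathsf v_j$ and $k>n$. Let $V$ be a weight of $L(S_k)_{\mathsf v}$. By Proposition 5.1 we have $V_{i,a}>0$. Hence $V_{i,a-j\hbar}=0$ for some $j$ with $1\le j\le n$.

Write $S_k=S_j+S'$, where $S'$ is a string starting at $a-j\hbar$. By Proposition 5.1, only the vacuum of $L(S')$ contributes to the weight $V$ in $L(S_j)\otimes L(S')$. By (4),
$$\dim L(S_k)_V\le\dim L(S_j)_V.$$
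So there are a constant $c$ and a finite set $\Sigma$, both independent of $k$, such that $L(S_k)_{\mathsf v}$ has dimension at most $c$ and has all its weights in $\Sigma$. Every $V\in\Sigma$ is effective, with $V_{i,a}>0$.

Let $\mathfrak a\subset\mathbb C[\operatorname{ch}\mathcal V]$ be the ideal of $\Sigma$. For infinitely many values of $b$, the form (3) has rank at most $c$ and
$$\phi_{W_{a,b}}(\mathsf Y_{-\mathsf v}\,\mathfrak a^c\,\mathsf Y_{\mathsf v})=0.$$
Both conditions are polynomial in $b$, so they hold for all $b$. ∎

### 5.3 Proof of Theorem 2(1) and 2(3)

**5.3.1.** If $W$ is rational, then $\sum_sD_{i,s}=0$ for each $i$. Hence $W$ is a finite sum of elements $W_{a,b}$ at various vertices. By (4) and Proposition 5.2, $L(W)$ lies in $\mathcal O$ and has effective weights.

Suppose $W$ and $W'$ are rational, and $D,D'$ agree on the support of $V$. Then $W'-W$ is a sum of elements $W_{a,b}$ whose points $(i,a)$ lie outside this support. Only the vacuum vectors of the modules $L(W_{a,b})$ contribute to the weight $V$ in $L(W)\otimes\bigotimes L(W_{a,b})$. By (4),
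$$\dim L(W')_V\le\dim L(W)_V.$$
Exchanging $W$ and $W'$ gives equality. This proves part 3.

To realize finitely many prescribed differences $D_{i,s}=W_{i,s}-W_{i,s+\hbar}$ by an effective $W$, solve for $W$ on a long interval in each relevant coset of $\hbar\mathbb Z$. Then add a large constant on the interval and extend by zero.

**5.3.2.** By (5), it remains to show that $L(W)\in\mathcal O$ forces $W$ to be rational.

If $i$ carries $g$ loops, then
$$\mathcal M(\delta_i,\mathsf w)=T^*\mathbb P\times\mathbb C^{2g},\qquad\mathbb P=\mathbb P^{\mathsf w_i-1}.$$
Let $e,e'\in\mathsf Y$ correspond under (Y3) and (Y4) to the fundamental classes of $\mathfrak X(\delta_i)$ and $\mathfrak X^{\rm nil}(\delta_i)$. Put $x=\operatorname{ch}_1\mathcal V_i$. For effective $W$, localization on $\mathbb P$ gives
$$\phi_W(e'x^ke)=\pm\int_{\mathbb P}x^k\operatorname{Euler}(T^*\mathbb P)=\pm\hbar^{-1}\,[u^{-k-1}]\,\psi_i(u),$$
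with signs depending at most on $\mathsf w$. The case $k=0$ and the polynomiality of $\phi_W$ show that the last sign is constant. By density, the identity between the outer terms holds for all $W$.

If $L(W)_{\delta_i}$ is finite-dimensional, then $x$ satisfies a polynomial equation on it. The coefficients of $\psi_i$ then satisfy a linear recurrence, so $\psi_i$ is rational. ∎

## 6. Characters

### 6.1 The decomposition theorem

**6.1.1.** In Sections 6.1 and 6.2, the parameters are non-resonant and $W$ is effective. Let $\mathcal M_0(W)$ be the fixed locus in $\mathcal M_0(\mathsf w)$.

Write a fixed point as the sum of a regular and an unframed representation. This decomposition is unique, so both summands are fixed, and the unframed one is zero. Therefore
$$\mathcal M_0(W)=\bigsqcup_U\mathcal S_U,$$
where $\mathcal S_U$ is the regular locus of $\mathcal M(U,W)$. For the same reason, $\mathcal N(V,W)=\pi^{-1}(0)$, and the fixed locus of $\mathsf Z$ is the fiber product over $\mathcal M_0(W)$.

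By the decomposition theorem [BBD],
$$\mathcal K_V:=\pi_*\mathbb C_{\mathcal M(V,W)}[\dim\mathcal M(V,W)]=\bigoplus_{\mathcal P}E_{\mathcal P}(V)\otimes\mathcal P.$$
Here the $\mathcal P$ are simple perverse sheaves, equivariant for scaling, and the $E_{\mathcal P}(V)$ are graded vector spaces. The cohomology of each $\mathcal P$ equals its stalk at the origin.

**6.1.2.** Let $\ell_V^W(t)$ be the graded multiplicity in $\mathcal K_V$ of the skyscraper sheaf at the origin. By Verdier duality, $\ell^W_V(t)=\ell^W_V(t^{-1})$.

The map in Theorem 2(2) is the map from the costalk of $\mathcal K_V$ at the origin to its stalk. It is an isomorphism on the skyscraper. For any other $\mathcal P$ it vanishes, because the costalk lies in positive degrees and the stalk in negative degrees. Thus
$$\dim L(W)_V=\ell_V^W(1).\tag{6}$$

Let $m_U^W(t)$ be the Poincaré polynomial of the stalk of $\mathrm{IC}(\overline{\mathcal S_U})$ at the origin, summed over irreducible components. It is zero if $\mathcal S_U$ is empty. For $U\neq0$ it lies in $t^{-1}\mathbb N[t^{-1}]$.

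### 6.2 Proof of Theorem 3

**6.2.1.** Let $x\in\mathcal S_U$. Take fixed points in the equivariant slice theorem [MO, Theorem 2.5.1 and Proposition 2.5.2]. It shows that $W-\mathsf CU$ is effective. It also shows that, over an analytic neighborhood of $x$, the map $\pi$ is the product of
$$\mathcal M(V-U,\,W-\mathsf CU)\to\mathcal M_0(W-\mathsf CU)$$
with a neighborhood of $x$ in $\mathcal S_U$.

Apply this at a general point of the support of a summand $\mathcal P$. The support is locally invariant under translations along $\mathcal S_U$, and it is contained in $\overline{\mathcal S_U}$. So it is an irreducible component $C$ of $\overline{\mathcal S_U}$.

Writing $\mathcal P=\mathrm{IC}(C,\mathcal E)$ for a simple local system $\mathcal E$, we obtain for each component $C$
$$\sum_{\mathcal E}\operatorname{rk}\mathcal E\cdot\dim_tE_{\mathrm{IC}(C,\mathcal E)}(V)=\ell^{\,W-\mathsf CU}_{V-U}(t).\tag{7}$$

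**6.2.2.** By Theorem 1 and localization, $\mathsf Y$ acts on $H(W)$ by homology classes of the fiber products over $\mathcal M_0(W)$. Such classes are elements of $\operatorname{Ext}^\bullet(\mathcal K_{V'},\mathcal K_V)$ acting on cohomology [CG, §8.6].

Simple perverse sheaves have no extensions in negative degree, and in degree zero they have only scalars. Put $E_{\mathcal P}=\bigoplus_VE_{\mathcal P}(V)$. It follows that the subspaces
$$\bigoplus_{\mathcal P}E_{\mathcal P}\otimes H^{\ge k}(\mathcal P)\subset H(W)$$
are submodules, and that on the associated graded $\mathsf Y$ acts only on the factors $E_{\mathcal P}$.

For $\mathcal P=\mathrm{IC}(C)$ we have $H^\bullet(\mathcal P)\neq0$, so $E_{\mathrm{IC}(C)}$ is a $\mathsf Y$-module. Its weights satisfy $V\ge U$, and the weight $U$ occurs once. By (5), it has $\chi_U\otimes L(W-\mathsf CU)$ as a subquotient.

By (6), this subquotient already accounts for the whole right-hand side of (7) at $t=1$. Therefore no nontrivial local system occurs, and
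$$E_{\mathrm{IC}(C)}\cong\chi_U\otimes L(W-\mathsf CU).$$
This proves the statement on composition factors. Taking the cohomology of $\mathcal K_V$ gives
$$P_V^W=\sum_{0\le U\le V}m_U^W\,\ell_{V-U}^{\,W-\mathsf CU},$$
which is (1).

A Laurent polynomial is uniquely the sum of a palindromic one and an element of $t^{-1}\mathbb Z[t^{-1}]$. Hence (1) determines $\ell$ and $m$ by induction on $\dim V$. ∎

### 6.3 Betti numbers

**6.3.1.** We compute the input of (1) by counting points, following [CBV, Ha]. For $c\in\mathbb C$ and for an arrow $h:i\to j$ of the double, put
$$\langle V,V'\rangle_c=\sum_{i,s}V_{i,s}V'_{i,s+c},\qquad\langle V,V'\rangle_h=\sum_sV_{i,s}V'_{j,s+t_h}.$$
The weight zero part of the tangent space gives
$$d=\dim\mathcal M(V,W)=\langle W,V\rangle_0+\langle V,W\rangle_\hbar+\sum_h\langle V,V\rangle_h-\langle V,V\rangle_0-\langle V,V\rangle_\hbar.$$

The graded moment map equations are defined over $\mathbb Z$. Let $n(V,W)$ be the number of their $\mathbb F_q$-solutions, stable or not, divided by the order of the group of graded automorphisms of $V$.

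Impose the equations by summing an additive character over all endomorphisms $\varphi$ of $V$ of degree $-\hbar$. Summing over $B$ and the reversed arrows then gives
$$n(V,W)=q^{\sum_{h\notin Q}\langle V,V\rangle_h+\langle V,W\rangle_\hbar-\langle V,V\rangle_\hbar}\sum_{[\varphi]}\frac{q^{\,c(\varphi)+\langle W,\ker\varphi\rangle_0}}{|\operatorname{Aut}\varphi|}.\tag{8}$$
Here $c(\varphi)$ is the dimension of the space of graded tuples $(X_h)_{h\in Q}$ commuting with $\varphi$. The conjugacy classes $[\varphi]$ are the decompositions of $V$ into strings, so (8) is an explicit finite sum.

**6.3.2.** In any solution, the image of $A$ generates a stable subrepresentation $V'$ with an unframed quotient $V''$. The equation on the off-diagonal blocks is linear. It is surjective, because a map $V'\to V''$ that commutes with the arrows and kills the image of $A$ is zero. Hence
$$n(V,W)=\sum_{V'+V''=V}|\mathcal M(V',W)(\mathbb F_q)|\;n(V'',0)\;q^{\sum_h\langle V'',V'\rangle_h+\langle V'',W\rangle_\hbar-\langle V'',V'\rangle_0-\langle V'',V'\rangle_\hbar}.\tag{9}$$

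Equations (8) and (9) determine $|\mathcal M(V,W)(\mathbb F_q)|$ recursively. It is a rational function of $q$ taking integer values, and hence a polynomial. By Katz's theorem [Ka] and purity,
$$P_V^W(t)=t^{d}\,|\mathcal M(V,W)(\mathbb F_q)|\Big|_{q=t^{-2}}.$$

### 6.4 Example of a resonance

**6.4.1.** Let $Q$ have two vertices, arrows $X_1,X_2:1\to2$, and an arrow $X_3:2\to1$. Give these arrows degree $0$, so that the reversed arrows have degree $\hbar$. Take
$$W=\delta_{1,0}+\delta_{2,\hbar},\qquad V=\delta_{1,0}+\delta_{2,0}.$$
The graded data are the scalars $A,X_1,X_2,X_3,B$, and there are no equations. Stability means $A\ne0$ and $(X_1,X_2)\ne0$. Thus $\mathcal M(V,W)$ is the total space of $\mathcal O(-1)^{\oplus2}$ over $\mathbb P^1$, and
$$P_V^W=t^{-3}+t^{-1}.$$

For $0<U<V$, the variety $\mathcal M(U,W)$ is a point or is empty, so (1) gives $m_U^W=0$. The recursion therefore returns $\ell_V^W=0$.

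On the other hand, $\mathcal N(V,W)=\{B=0\}$ is a divisor of class $c_1(\mathcal O(-1))\neq0$. By Theorem 2(2),
$$\dim L(W)_V=1.$$
So the hypothesis of Theorem 3 cannot be removed.
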